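\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\renewcommand{\AA}{\mathbb{A}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\shL}{\mathscr{L}}
\newcommand{\foA}{\mathfrak{A}}
\newcommand{\foC}{\mathfrak{C}}
\newcommand{\foE}{\mathfrak{E}}
\newcommand{\foG}{\mathfrak{G}}
\newcommand{\foJ}{\mathfrak{J}}
\newcommand{\foS}{\mathfrak{S}}
\newcommand{\foU}{\mathfrak{U}}
\newcommand{\foV}{\mathfrak{V}}
\newcommand{\foW}{\mathfrak{W}}
\newcommand{\foX}{\mathfrak{X}}
\newcommand{\foY}{\mathfrak{Y}}
\newcommand{\maxid}{\mathfrak{m}}
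\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[Abelian factors under reduction]{Abelian factors and abelian fibrations under reduction modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety with $c_1=0$ in characteristic $p\geq 11$ that lifts projectively to characteristic zero.
We show that the abelian factor in the Beauville--Bogomolov decomposition of the lifting survives, with its full dimension,
on a finite \'etale covering of $X$. If also $c_2=0$, then $X$ is an \'etale quotient of an abelian variety.
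We also show that abelian fibrations cannot degenerate in the manner of quasi-elliptic fibrations when $p\geq 11$.
No restriction on the dimension and no ordinarity assumption is needed. These statements fail for $p\leq 5$: we construct a uniruled
threefold in characteristic five that lifts to a hyperelliptic threefold. Only the prime $p=7$ remains undecided.
\end{abstract}

\maketitle
\tableofcontents

%===========================================================
\section*{Introduction}

Let $R$ be a complete discrete valuation ring with field of fractions $K$ and algebraically closed residue field $k$
of characteristic $p>0$. Let $\foX$ be a smooth projective $R$-scheme with geometrically connected fibers $X_K$ and $X_k$.
If $K$ has characteristic zero and $c_1=0$, the \emph{Beauville--Bogomolov Decomposition} (\cite{Bog}, \cite{Bea}) provides a finite \'etale covering
$Y\times A$ of the geometric generic fiber, with $Y$ simply connected and $A$ an abelian variety. We refer to $A$ as the \emph{abelian factor}.
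By Yau's work \cite{Yau}, the factor $Y$ is a point precisely when $c_2=0$.
A variety with a finite \'etale covering by an abelian variety will be called \emph{hyperelliptic}; abelian varieties are included.

In small characteristic, part of the abelian factor can be lost on the closed fiber.
For $p\leq 3$, a bielliptic surface may specialize to one of the quasi-bielliptic surfaces of Bombieri and Mumford \cite{BM}.
An elliptic fibration then turns into a fibration in cuspidal rational curves, although the total space stays smooth.
The cause is an automorphism of order $p$ of an elliptic curve. Abelian varieties of dimension $g$ can have such automorphisms
for all $p\leq 2g+1$, so one might expect the same phenomenon in every characteristic, once the dimension is large. This leads to three questions:

\begin{enumerate}
\item Is a variety with $c_1=c_2=0$ that lifts to characteristic zero hyperelliptic?
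\item More generally, does the abelian factor survive on the closed fiber?
\item Is the reduction of an abelian fibration with smooth total space again an abelian fibration?
\end{enumerate}

R\"ossler and Schr\"oer \cite{RS} answered (i) affirmatively in dimension $n$ for $p\geq 2n+2$
(the revised version of their paper has $p\geq 2n+1$). Their method is to ensure that the covering group has order prime to $p$.
The other results in this direction concern $X_k$ alone. Mehta and Srinivas \cite{MS} proved that ordinary varieties with free tangent sheaf are hyperelliptic.
Patakfalvi and Zdanowicz \cite{PZ} found a weak decomposition for Frobenius split varieties with $c_1=0$.
Recently Fan and Zhang \cite{FZ} showed, without ordinarity, that the Albanese map of a smooth projective variety with $c_1=0$ splits after an isogeny.
These decompositions do not compare the abelian factor of $X_k$ with that of a lifting.

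We show that all three questions have a positive answer for $p\geq 11$, \emph{in every dimension}, and a negative answer for $p\leq 5$.
The first main result allows $K$ of either characteristic.

\begin{maintheorem}
(See Thm.\ \ref{hyperelliptic} and Cor.\ \ref{chern})
Suppose $p\geq 11$. If the geometric generic fiber of a smooth proper $R$-scheme is hyperelliptic, so is the closed fiber.
In particular, a smooth projective variety over $k$ with $c_1=c_2=0$ that lifts projectively to characteristic zero is hyperelliptic.
\end{maintheorem}

When $c_2\neq 0$ we obtain the following decomposition. Its main content is the value of $\dim(A)$.

\begin{maintheorem}
(See Thm.\ \ref{decomposition})
Suppose $p\geq 11$. Let $X$ be a smooth projective variety over $k$ with $c_1=0$, having a projective lifting to characteristic zero
whose abelian factor has dimension $g$. Then $X$ has a finite \'etale covering of the form $(Z\times A)/H$,
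where $A$ is an abelian variety of dimension $g$, the subgroup scheme $H\subset A$ is infinitesimal, and $Z$ is a simply connected projective scheme with $H$-action.
\end{maintheorem}

The next result extends to all dimensions, for fibrations that deform to abelian ones, the fact that quasi-elliptic fibrations are confined to small primes.
As in \cite{LS}, a \emph{para-abelian variety} is a torsor under an abelian variety.

\begin{maintheorem}
(See Thm.\ \ref{fibrations})
Suppose $p\geq 11$. Let $f:\foX\ra\foS$ be a projective morphism between smooth $R$-schemes with geometrically connected fibers over $R$.
Assume that the generic fiber of $f$ is para-abelian, and that the generic fiber $W$ of $X_k\ra S_k$ has $h^0(\O_W)=1$.
Then the geometric generic fiber of $X_k\ra S_k$, with reduced structure, is an abelian variety.
\end{maintheorem}

The surface case suggests the bound $p\geq 5$, but this is false:

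\begin{maintheorem}
(See Thm.\ \ref{five})
There is a smooth projective uniruled threefold in characteristic five that lifts projectively to a hyperelliptic threefold.
Theorems A, B and C fail for $p=2,3,5$.
\end{maintheorem}

We do not know what happens for $p=7$.

Here is the idea behind the positive results. The valuation given by the closed fiber of $\foX$ strictly minimizes the order of a volume form.
If the covering that controls the abelian variety is ramified at this valuation, we average over a N\'eron model and obtain a second valuation,
at which the volume form has no larger order. This comparison rests on an inequality of Reid--Tai type for wild group actions.
For an automorphism $c$ with $c^p=1$ of a vector space $T$ in characteristic $p$, write $D(c,T)=\sum b_i(b_i-1)/2$, where the $b_i$ are the sizes of the Jordan blocks.

\begin{maintheorem}
(See Thm.\ \ref{jacobian})
Let $Q\subset S_{pr}$ be a non-trivial $p$-group with cyclic center, and $c$ a central element of order $p$. Let $Q$ act faithfully on an integral smooth affine $R$-scheme $\foV$.
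Let $w$ be a smooth valuation with inertia group $Q$ and center $z\in\foV$. If $D(c,\Theta_{\foV/R}\otimes\kappa(z))\geq (p-1)r$,
then the different of $w$ over the field of invariants is at most the discrepancy of $w$ over $\foV$.
\end{maintheorem}

For linear actions of the group of order $p$, the condition $D\geq p-1$ is Yasuda's criterion for log canonical quotients \cite{Ya2}.
The strategy of measuring a quotient by summing over torsors is that of his wild McKay correspondence \cite{Ya1}.
We have to treat non-linear actions of non-abelian groups, and do so with an operator built from divided differences.
On an abelian variety we shall find $D\geq r(p-1)(p-3)/8$, which explains the bound $p\geq 11$.
The tame counterpart of this part of the argument is the work of Koll\'ar and Larsen \cite{KL}.

Section \ref{Generalities} fixes terminology on valuations. Section \ref{Automorphisms} bounds Jordan blocks on Lie algebras,
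and Section \ref{Wild} proves Theorem E. In Section \ref{Models} we construct models on which N\'eron models act.
These ingredients are combined in Section \ref{Inertia}. Theorem C is deduced in Section \ref{Fibrations}, and Theorems A and B in Section \ref{Liftability}.
Section \ref{Small} contains the examples.

%===========================================================
\section{Generalities}
\label{Generalities}

We keep the notation $R,K,k$, and write $\pi\in R$ for a uniformizer. To \emph{enlarge} $R$ means to replace it by its normalization in a finite extension of $K$.
All schemes are separated, and connected schemes are non-empty. For odd $p$, we fix an odd prime $\ell$ that generates $(\ZZ/p^2\ZZ)^\times$.

Let $K\subset E$ be a finitely generated extension of transcendence degree $n$. A discrete valuation $w$ of $E$ is called \emph{smooth} if its ring $\O_w$
is the local ring of a smooth $R$-scheme at a generic point of the closed fiber. Equivalently, $\O_w$ dominates $R$, has uniformizer $\pi$,
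and its residue field $\kappa(w)$ has transcendence degree $n$ over $k$. To see that this suffices, lift a transcendence basis to $x_1,\ldots,x_n\in\O_w$.
Then $\O_w$ is a local ring on the normalization of $R[x_1,\ldots,x_n]$ in $E$. This normalization is flat and of finite type over $R$, with closed fiber reduced at the point in question.
The residual transcendence degree of an extension of valued fields is at most its transcendence degree. Hence smooth valuations restrict to smooth valuations on intermediate fields.
They also remain smooth when $R$ is enlarged.

A non-zero form $\omega\in(\Omega^n_{E/K})^{\otimes m}$ has an order $w(\omega)$, measured against a generator of $(\Omega^n_{\O_w/R})^{\otimes m}$.
Suppose $E$ is finite and separable over the function field of a smooth $R$-scheme $\foU$, on which $w$ has a center.
Write $J(w/\foU)\geq 0$ for the valuation of the Jacobian determinant of $\Spec(\O_w)\ra\foU$.
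If $\omega$ is $\pi^b$ times a generator of $\omega_{\foU/R}^{\otimes m}$ near the center, then
\begin{equation}
\label{order}
w(\omega)=b+m\,J(w/\foU).
\end{equation}
We have $J(w/\foU)=0$ if and only if the center is a generic point of the closed fiber and $w$ is unramified over the corresponding valuation $v$.
Here ``unramified'' includes separability of the residue field extension.
If the center is such a generic point we also write $J(w/v)$; this is the \emph{different}. If $E$ is the function field of $\foU$, then $J(w/\foU)$ is the \emph{discrepancy}.

Let $E_0\subset E$ be a finite Galois extension of function fields of geometrically integral $K$-varieties, and $v$ a smooth valuation of $E_0$.
By Epp's Theorem (\cite{Epp}, see also \cite{Stacks}, Tag 09F9), all extensions $w$ of $v$ become smooth after enlarging $R$.
The \emph{inertia group} consists of the automorphisms that fix $w$ and act trivially on $\kappa(w)$.
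Since the ramification index is now one, it is a $p$-group.

We use the same terminology for \emph{pro-smooth} $R$-schemes, that is, locally noetherian schemes that are locally filtered limits of smooth affine $R$-schemes with \'etale transition maps.
The basic example is the spectrum of the strict henselization $\Lambda$ of a smooth valuation ring.

\begin{lemma}
\label{fixed}
Let $\tau$ be an automorphism of a pro-smooth $R$-scheme, of finite order prime to $p$.
If $\tau$ fixes a geometric point of the closed fiber, it fixes one of the generic fiber.
\end{lemma}

\proof
Passing to a stable affine neighborhood and descending, we may assume that the scheme is smooth.
The fixed scheme is then smooth (\cite{Edi}, Proposition 3.4), and in particular flat over $R$.
\qed

\medskip
Finally, let $B$ be an abelian variety over the field of fractions of $\Lambda$, let $\Gamma$ be the absolute Galois group of this field,
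and let $\foG$ be the identity component of the N\'eron model. The rational Tate module of the closed fiber $\foG_\kappa$ is
\begin{equation}
\label{tate}
V_\ell(\foG_\kappa)=V_\ell(B)^\Gamma.
\end{equation}
If $B[\ell]$ is constant then $B$ is \emph{semistable}: the group $\foG_\kappa$ is semi-abelian, and $\Gamma$ acts unipotently on $V_\ell(B)$.
For these facts see \cite{SGA7}, Expos\'e IX, 2.2, 3.5 and 4.7.

%===========================================================
\section{Automorphisms of algebraic groups}
\label{Automorphisms}

R\"ossler and Schr\"oer showed that an automorphism of order $p\geq 5$ of an abelian variety acts non-trivially on the Lie algebra \cite{RS}.
We need a quantitative form of this. Note that
$$
D(c,T)=\sum_{s\geq 1}\operatorname{rank}(c-1)^s.
$$
So this number is unchanged by dualizing, and does not increase on passing to subquotients.

Let $Q$ be a finite $p$-group acting on a finite-dimensional vector space $V$ of characteristic zero. We say that $Q$ acts \emph{purely} if $V^Q\neq V$,
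and $V^{Q'}=V^Q$ for every non-trivial normal subgroup $Q'\subset Q$.
Suppose a finite $p$-group $I$ acts non-trivially on $V$, and let $N\subset I$ be maximal among the normal subgroups with $V^N\neq V^I$.
Then $I/N$ acts purely on $V^N$.

\begin{proposition}
\label{jordan}
Let $O$ be a smooth connected commutative algebraic group over an algebraically closed field of characteristic $p\geq 3$.
Let a finite $p$-group $Q$ act on $O$ by group automorphisms, and suppose that it acts purely on $V=V_\ell(O)$.
Then $\dim(V/V^Q)=(p-1)r$ for some integer $r\geq 1$, and the following holds:
\begin{enumerate}
\item The center of $Q$ is cyclic.
\item The group $Q$ embeds into the symmetric group $S_{pr}$.
\item Each central element $c$ of order $p$ has $D(c,\Lie(O))\geq r(p-1)(p-3)/8$.
\end{enumerate}
\end{proposition}

\proof
No non-trivial central element has the eigenvalue one on $V/V^Q$. So the dimension is a multiple of $p-1$, and every eigencharacter of the center is injective. This gives (i).

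For (ii) we follow Minkowski's method (compare \cite{Ser2}). The action on $V/V^Q$ is faithful, so reducing a stable lattice gives
$Q\subset\GL_{(p-1)r}(\FF_\ell)$. By the choice of $\ell$, the number $\ell^i-1$ is divisible by $p$ only for $i=(p-1)j$, and then has $p$-adic valuation $1+\val_p(j)$.
So the Sylow $p$-subgroups of $\GL_{(p-1)r}(\FF_\ell)$ have order $p^{r+\val_p(r!)}$.
The subgroup $C_p\wr S_r$ therefore contains one of them, and $Q$ embeds into $C_p\wr S_r\subset S_{pr}$.

For (iii), divide $O$ by its largest smooth connected unipotent subgroup, and let $B$ be the image of $c-1$ on the semi-abelian quotient.
Then $\Lie(B)$ is a subquotient of $\Lie(O)$. We have $V_\ell(B)\simeq V/V^Q$, whence $\dim(B)\geq r(p-1)/2$.
The relation $1+c+\ldots+c^{p-1}=0$ holds on $B$. Considering the toric and abelian parts separately, we see that $1-c$ is an isogeny of $B$ of degree $\det(1-c\mid V_\ell(B))=p^r$.
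The Lie algebra of its kernel thus has dimension at most $r$. In other words, $c$ has at most $r$ Jordan blocks on $\Lie(B)$.
By convexity, $\sum b_i(b_i-1)/2\geq r\beta(\beta-1)/2$ with $\beta=(p-1)/2$.
\qed

%===========================================================
\section{Wild ramification}
\label{Wild}

In this section $Q\subset S_{pr}$ is a non-trivial $p$-group with cyclic center, and $c$ is a central element of order $p$.

\begin{theorem}
\label{jacobian}
Let $Q$ act faithfully on an integral smooth affine $R$-scheme $\foV$ with function field $E$.
Let $w$ be a smooth valuation of $E$ with inertia group $Q$ and center $z\in\foV$, and $v$ be its restriction to $E^Q$.
If $D(c,\Theta_{\foV/R}\otimes\kappa(z))\geq(p-1)r$, then $J(w/v)\leq J(w/\foV)$.
\end{theorem}

We first prove two lemmas on a local field $F$ with finite residue field $\FF_q$ of characteristic $p$.
The valuation is normalized by $\val(F^\times)=\ZZ$, and extended to algebraic extensions. We refer to \cite{Ser1}, Chapter IV for ramification groups.
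Let $F\subset L$ be a totally ramified Galois extension with group $Q$, and $M$ be a finite free $\O_L$-module with semilinear $Q$-action.
By Galois descent, $M_0=\O_L\otimes_{\O_F}M^Q$ is a submodule of $M$ of full rank. Write $\ind(M)$ for the valuation of the determinant of this inclusion.

\begin{lemma}
\label{index}
Let $u$ be the largest upper ramification break of $F\subset L$. Then
$$
\ind(M)\geq D(c,M/\maxid_LM)\cdot\lfloor (u+1)/p\rfloor.
$$
\end{lemma}

\proof
Choose a uniformizer $\theta\in\O_L$ and set $i(\sigma)=\val(\sigma\theta-\theta)$.
The last non-trivial ramification group is central and elementary abelian, so it equals $\langle c\rangle$.
For $\sigma\notin\langle c\rangle$, the number $i(\sigma)$ is thus smaller than $i(c)$, and depends only on the coset $\sigma\langle c\rangle$.
Let $\Sigma$ be a set of representatives for the non-trivial cosets, and set $t=i(c)+\sum_{\sigma\in\Sigma}i(\sigma)$.
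By \cite{Ser1}, Chapter IV, \S3, Lemma 3,
$$
u+1=i(c)+\sum_{\sigma\neq 1}i(\sigma)=pt.
$$
Put $\Sigma'=\Sigma\cup\{1,c\}$, and define an element of the twisted group ring by
$$
\Delta=\sum_{\sigma\in\Sigma'}\frac{d_1}{d_\sigma}\,\sigma,\qquad\text{where}\quad d_\sigma=\prod_{\tau\in\Sigma',\ \tau\neq\sigma}(\sigma\theta-\tau\theta).
$$
We have $\val(d_1)=t$ and $d_1/d_c\equiv-1$ modulo $\maxid_L$. For $\sigma\in\Sigma$ we have $\val(d_\sigma)=t-i(c)+i(\sigma)<t$.
So $\Delta$ has coefficients in $\O_L$, and $\Delta\equiv 1-c$ modulo $\maxid_L$.

For each polynomial $f$ over $\O_F$, the sum $\sum_{\sigma\in\Sigma'} f(\sigma\theta)/d_\sigma$ is a divided difference of $f$, hence a polynomial over $\O_F$ in the $\sigma\theta$.
Since $\O_L=\O_F[\theta]$, this gives $\Delta(\O_L)\subset d_1\O_L$.
The dual module $M_0^\vee$ has a basis of invariant vectors, and $\Delta$ is $\O_F$-linear. It follows that
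$\Delta^s(M_0^\vee)\subset\maxid_F^{s\lfloor t\rfloor}M_0^\vee$ for all $s\geq 0$.

Now choose $e_j\in M^\vee$ lifting generators of the Jordan blocks of $c$ on $M^\vee/\maxid_LM^\vee$, of sizes $b_j$.
The vectors $\Delta^se_j$, $0\leq s<b_j$ form a basis of $M^\vee\subset M_0^\vee$.
So the determinant of this inclusion has valuation at least $\lfloor t\rfloor\sum b_j(b_j-1)/2$.
\qed

\begin{lemma}
\label{count}
The number of totally ramified Galois extensions $F\subset L$ with group isomorphic to $Q$ and largest upper break $u$ is at most
$C\,q^{(1-1/p)ru+r}$, where $C$ depends only on $p,r,u$.
\end{lemma}

\proof
The non-trivial orbits of $Q\subset S_{pr}$ have sizes $p^m$, and the numbers $p^{m-1}$ add up to at most $r$.
Each such orbit gives a tower $F=F_0\subset\ldots\subset F_m$ of cyclic extensions of degree $p$ inside $L$.
Together these towers determine $L$, because the permutation action is faithful.

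Consider one tower, and let $j_i$ be the break of $F_{i-1}\subset F_i$. Set $u_i=\varphi_{L/F_i}(l)$, where $l$ is the largest lower break of $F\subset L$
and $\varphi$ is the Herbrand function. Then $u_0=u$ and $j_i\leq u_{i-1}$, and transitivity gives $u_i=pu_{i-1}-(p-1)j_i$.
So $u_i+j_i\leq pu_{i-1}$, and induction yields $u_i+j_1+\ldots+j_i\leq p^iu$. Using $j_m\leq u_{m-1}$ we get
$$
j_1+\ldots+j_m\leq p^{m-1}u.
$$
By local class field theory, a local field $F'$ with residue field $\FF_q$ has at most $|F'^\times/F'^{\times p}U^{j+1}|$ cyclic extensions of degree $p$ and break $j$,
where the $U^i$ are the higher unit groups. If $p$ divides $i$, the $p$-th powers surject onto $U^i/U^{i+1}$,
except for at most one value of $i$, where the cokernel has order at most $p$. So this number is at most
$p^2q^{j-\lfloor j/p\rfloor}\leq p^2q^{(1-1/p)j+1}$.
Multiply over all steps of all towers, use $m\leq p^{m-1}$, and sum over the boundedly many tuples of breaks.
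\qed

\medskip
\emph{Proof of Theorem \ref{jacobian}.}
Set $\delta=J(w/v)$ and $a=J(w/\foV)$, and let $n$ be the relative dimension of $\foV$.

\medskip\noindent
\textbf{Step 1:} \emph{Passage to local fields.}
Let $\foU$ be a smooth affine $R$-scheme with function field $E^Q$ and irreducible closed fiber, giving the valuation $v$.
Let $\foW$ be its normalization in $E$. Since $w$ is the only extension of $v$, we can shrink $\foU$ so that the following holds:
\begin{enumerate}
\item The scheme $\foW$ is smooth, and $Q$ acts trivially on it modulo $\pi$.
The morphism $\foW\ra\foU$ is finite and flat, and is a $Q$-torsor where $\pi$ is invertible.
\item There is an equivariant morphism $\foW\ra\foV$. The Jacobians of $\foW\ra\foU$ and $\foW\ra\foV$ are unit multiples of $\pi^\delta$ and $\pi^a$.
\item We have $D(c,\Theta_{\foV/R}\otimes\kappa(y))\geq(p-1)r$ at all points $y\in\foW$ where $\pi$ vanishes.
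\item For each subgroup $H\subset Q$ of index $p$, the induced $Q/H$-torsor extends equivariantly to a smooth scheme $\foW_H$,
finite and flat over $\foU$, with Jacobian divisible by $\pi$.
\end{enumerate}
These data and conditions descend to a finitely generated subring $R_0\subset R$ with $\pi\in R_0$ and $p\in\pi R_0$,
such that the fibers of $\foU$ over $R_0/\pi R_0$ are geometrically irreducible.
Choose an integral curve in $\Spec(R_0)$ that meets the zero locus of $\pi$ without lying in it. Normalizing and completing, we obtain a homomorphism
$R_0\ra\O_F$, for a local field $F$, with $0<e=\val(\pi)<\infty$. After a ramified extension we have $e>pr$.
It then suffices to prove $e(\delta-a)\leq pr$.

We base-change everything to $\O_F$, and let $F$ run through its unramified extensions. Thus $q\ra\infty$ while $e$ stays fixed.
All constants below are independent of $q$. The set $\foU(\O_F)$ has canonical volume $|\foU(\FF_q)|/q^n$, which tends to one by the Lang--Weil estimate.

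\medskip\noindent
\textbf{Step 2:} \emph{Points with small inertia.}
Each $x\in\foU(\O_F)$ defines a $Q$-torsor over $F$. If its inertia group is not all of $Q$, it lies in a subgroup $H$ of index $p$.
Then $x$ lifts to an $\O_F$-point on one of the $p$ unramified twists of $\foW_H$. These twists are smooth, have bounded volume,
and map to $\foU$ with Jacobian in $\maxid_F$. So such points $x$ have total volume $O(1/q)$.

For each remaining point the torsor is $\Spec(L)$, for a totally ramified Galois extension $L$ with an identification $\Gal(L/F)=Q$,
and $x$ lifts to an equivariant point $y\in\foW(\O_L)$. The discriminant of $L$ divides that of $\foW\ra\foU$ at $x$, and hence a fixed power of $\pi$.
So the largest upper break $u$ belongs to a finite set that does not depend on $q$.

\medskip\noindent
\textbf{Step 3:} \emph{The contribution of one torsor.}
Fix $L$ and the identification. Choosing algebra generators that are permuted by $Q$, we obtain an equivariant closed embedding $\foW\subset\AA^N$, independent of $q$ and $L$.
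Let $d$ be the degree of its generic fiber. The equivariant $\O_L$-points of $\AA^N$ form a free $\O_F$-module $\Pi=(\O_L^N)^Q$ of rank $N$.
The variety $\foW\otimes L$ descends to a smooth closed subscheme $W'$ of the affine space $\Pi\otimes F$, again of degree $d$.
The equivariant points of $\foW(\O_L)$ form the analytic manifold $W'(F)\cap\Pi$.

Endow this manifold with the measure for which the lattices
$$
T_yW'\cap\Pi=(y^*\Theta_{\foW})^Q
$$
have volume one. Its total measure is at most $\binom{N}{n}d$ (compare \cite{Oes}).
Indeed, fix a basis of $\Pi$. At each point, one of the coordinate projections $\Pi\ra\O_F^n$ is bijective on the above saturated lattice, and hence locally preserves measure.
By B\'ezout's Theorem, the fibers of such a projection contain at most $d$ isolated points of $W'$.

With respect to these lattices, the Jacobian of $W'\ra\foU\otimes F$ at $y$ has valuation $\ind(y^*\Theta_\foW)+e\delta$.
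The equivariant inclusion $y^*\Theta_\foW\subset y^*\Theta_\foV$ has determinant of valuation $ea$. Lemma \ref{index} and (iii) therefore give
$$
\ind(y^*\Theta_\foW)+ea\geq\ind(y^*\Theta_\foV)\geq (p-1)r\,(u/p-1).
$$
So the points $x$ with the given torsor have volume at most a constant times
$$
q^{-e(\delta-a)-(1-1/p)ru+(p-1)r}.
$$
Summing over all torsors with Lemma \ref{count}, we obtain $1+o(1)\leq C'q^{\,pr-e(\delta-a)}$ for some constant $C'$. Hence $e(\delta-a)\leq pr$.
\qed

%===========================================================
\section{Equivariant models}
\label{Models}

Let $\Lambda$ be the strict henselization of a smooth valuation ring, with field of fractions $\tilde F$ and residue field $\kappa$. The case $\Lambda=R$ is allowed.
Let $B$ be an abelian variety over $\tilde F$, and $\foG$ be the identity component of its N\'eron model.
We will often use that the image of $\foG(\Lambda)$ is dense in $\foG\otimes\kappa'$, for every field extension $\kappa\subset\kappa'$.

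Let $P$ be a $B$-torsor. A \emph{model} of $P$ is a $\Lambda$-scheme locally of finite type, pro-smooth over $R$, with generic fiber $P$ and irreducible closed fiber.
A valuation of $\tilde F(P)$ is \emph{admissible} if it dominates $\Lambda$, is discrete with uniformizer $\pi$, and has residual transcendence degree $\dim(P)$ over $\kappa$.
Every admissible valuation is given by the closed fiber of some model. To see this, descend $P$ to a finitely generated subfield over which $\tilde F$ is unramified; there the valuation becomes smooth.

The following is a form of Weil's regularization of birational actions \cite{Wei}.

\begin{proposition}
\label{regularization}
For each admissible valuation $w$ there is a model $\foV$ of $P$ on which $w$ has a center, and such that the action of $B$ extends to an action of $\foG$.
If a finite group acts compatibly on $\Lambda$ and $P$ and fixes $w$, we can arrange that it acts on $\foV$.
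\end{proposition}

\proof
The closed fiber of $\foG\otimes\O_w$ defines a valuation on the function field of $B\times P$. Let $w^*$ be its restriction along the action map $B\times P\ra P$.
Counting transcendence degrees shows that $w^*$ is admissible. Choose a model $\foV_0$ giving $w^*$.
Intersecting conjugates, we may assume that it is stable under the finite group. All further steps are canonical.

Consider the birational self-map $\alpha(\gamma,x)=(\gamma,\gamma+x)$ of $\foG\times\foV_0$.
The valuation given by the closed fiber of $\foG\times\foV_0$ is the restriction of the one given by $(\foG\times\foG)\otimes\O_w$, along $(\gamma,\gamma',x)\mapsto(\gamma,\gamma'+x)$.
Under this map, $\alpha$ is covered by the automorphism $(\gamma,\gamma',x)\mapsto(\gamma,\gamma+\gamma',x)$. So $\alpha$ preserves the valuation.
The open set $\Omega$ where $\alpha$ is a local isomorphism thus contains the generic fiber and meets the closed fiber.
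With $\iota(\gamma,x)=(-\gamma,x)$ we have $\alpha^{-1}=\iota\alpha\iota$, hence $\iota\alpha(\Omega)=\Omega$.
So replacing $\foV_0$ by the projection of $\Omega$ does not change $\Omega$, and we may assume that $\Omega\ra\foV_0$ is surjective.

For $\gamma\in\foG(\Lambda)$, let $\foV_\gamma$ be the scheme $\foV_0$, regarded as a model via $x\mapsto\gamma+x$.
Suppose a valuation of $\tilde F(P)$ has centers $y_i\in\foV_{\gamma_i}$ for $i=1,2$. By density, there is a $\gamma$ with $(\gamma-\gamma_i,y_i)\in\Omega$ for both $i$.
Then both local rings equal the local ring at the center on $\foV_\gamma$.
So gluing the $\foV_\gamma$ along the open sets where the birational maps between them are local isomorphisms gives a separated scheme $\foV$, which is a model.

The domain of definition of the action $\foG\times\foV\dashrightarrow\foV$ contains $\Omega$, and is stable under $\foG(\Lambda)$ acting on either factor. By density it is everything.
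Likewise, the domain of $\foG\otimes\O_w\dashrightarrow\foV$ meets the closed fiber and is stable under $\foG(\Lambda)$.
So it contains the zero section, which means that $w$ has a center.
\qed

\medskip
On projective models no gluing is necessary. The argument for this goes back to Matsusaka and Mumford \cite{MM}.

\begin{proposition}
\label{action}
Let $\foY$ be a projective $\Lambda$-scheme that is pro-smooth over $R$. Suppose that its generic fiber $Y$ is smooth and geometrically connected, with $\omega_Y$ of finite order.
If $B$ is semistable and acts faithfully on $Y$, then $\foG$ is an abelian scheme, and acts on $\foY$ with finite stabilizers.
\end{proposition}

\proof
The closed fiber of $\foY$ is regular and connected, hence a principal prime divisor, and it is geometrically irreducible.
So $\foG\times\foY$ carries a nowhere vanishing pluricanonical form. The shear $\alpha$ preserves this form, because $B$ has no non-trivial characters.
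Let $\nu$ be the valuation given by the closed fiber of $\foG\times\foY$. Since $\foY$ is proper and $\alpha$ is a map over $\foG$, the valuation $\alpha(\nu)$ has a center.
By \eqref{order} its discrepancy is zero, so $\alpha(\nu)=\nu$.

Let $\Lambda'$ be the local ring of $\foG$ at the generic point of the closed fiber. Then $\alpha$ is an isomorphism in codimension one on the regular scheme $\foY\otimes\Lambda'$.
For an ample sheaf $\shL$ on $\foY$, the pullback $\alpha^*\shL$ extends to an invertible sheaf $\shL'$, numerically equivalent to $\shL$ on the generic fiber.
On an irreducible projective scheme, numerical triviality of $\shL'\otimes\shL^{-1}$ is detected by its intersection numbers with itself and $\shL$ (\cite{SGA6}, Expos\'e XIII, Theorem 4.6).
These numbers are constant in flat families. So $\shL'$ is ample as well, and $\alpha$ is an automorphism of $\foY\otimes\Lambda'$.
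It therefore is an automorphism over an open set $U\subset\foG$ that meets the closed fiber. The translates of $U$ by points of $U(\Lambda)$ cover the closed fiber of $\foG$, so the action extends.

An abelian subvariety fixing a point of $Y$ acts trivially on all infinitesimal neighborhoods of the point, hence on $Y$. So the stabilizers on $Y$ are finite, and thus of bounded order.
By Lemma \ref{fixed}, the geometric stabilizers on the closed fiber contain no points of large prime order. Since $\foG_\kappa$ is semi-abelian, they are finite.
Its maximal torus has a fixed point by Borel's Theorem, so this torus is trivial.
\qed

%===========================================================
\section{Inertia groups}
\label{Inertia}

Let $\foX$ be an integral smooth $R$-scheme of relative dimension $n$ with irreducible closed fiber, and $v$ be the resulting valuation on its function field $E_0$.
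Assume that $\omega_{\foX/R}^{\otimes m}$ has a nowhere vanishing section $\omega$, for some $m\geq 1$.
Let $E_0\subset E_1$ be a finite Galois extension, and $w_1$ be a smooth extension of $v$, with inertia group $I$.
Given a normal subgroup $N\subset I$, we write $Q=I/N$ and $E=E_1^N$, and let $w$ be the restriction of $w_1$ to $E$.

Suppose that $E=F(P)$, for a $Q$-stable subfield $F\supset K$ and a para-abelian variety $P$ over $F$, such that:
\begin{enumerate}
\item[(a)] The rational map $P\dashrightarrow X_K$ is a morphism, and the pullback of $\omega$ generates $(\Omega^n_{P/K})^{\otimes m}$.
\item[(b)] Each valuation of $E$ that agrees with $w$ on $F$ has a center on $\foX$.
\end{enumerate}
Birational maps between para-abelian varieties are isomorphisms, so $Q$ acts on $P$ and on the abelian variety $B=\Aut^0_{P/F}$.
It also acts on the strict henselization $\Lambda$ of $\O_w\cap F$, trivially on the residue field $\kappa$.
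With $\foG$ as in Section \ref{Models}, we get an action on $\foG_\kappa$ by group automorphisms. The following is the key step.

\begin{proposition}
\label{key}
If $p\geq 11$, the group $Q$ does not act purely on $V_\ell(\foG_\kappa)$.
\end{proposition}

\proof
Suppose that it does. In particular $N\neq I$.
Extend $w$ to a valuation $\tilde w$ of $\tilde F(P)=E\otimes_F\tilde F$ dominating $\Lambda$. This is admissible.
The action of $Q$ on $\O_w\otimes\Lambda$ is trivial modulo $\pi$, so $Q$ fixes $\tilde w$ and acts trivially on its residue field.
Let $\foV$ be the model provided by Proposition \ref{regularization}, and $z\in\foV$ the center of $\tilde w$.

Regard $z$ as a geometric point of the closed fiber, and consider its orbit $O$ under $\foG_\kappa$. This is a smooth connected commutative algebraic group with $Q$-action,
and $\Lie(O)$ embeds equivariantly into the fiber of $\Theta_{\foV/R}$ at $z$.
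A point of order $\ell$ on $\foG_\kappa$ lifts to a section of order $\ell$, which acts on $P$ without fixed points. By Lemma \ref{fixed} it does not stabilize $z$.
Hence $V_\ell(O)=V_\ell(\foG_\kappa)$. Proposition \ref{jordan} now shows that $Q$ has cyclic center, embeds into $S_{pr}$, and satisfies
$$
D(c,\Theta_{\foV/R}\otimes\kappa(z))\geq r(p-1)(p-3)/8\geq (p-1)r.
$$
This is the only place where $p\geq 11$ is used.

A $Q$-stable affine neighborhood of $z$ descends to a smooth affine $R$-scheme with $Q$-action, whose function field is $E'=E\otimes_FF'$
for some finite $Q$-stable subextension $F'\subset\tilde F$. Let $w'$ and $v'$ be the restrictions of $\tilde w$ to $E'$ and $E'^Q$.
The strict henselization of $w'$ equals that of $w$, and has degree $|Q|$ over the strict henselizations of both $v'$ and $v$.
So $v'$ is unramified over $v$. Theorem \ref{jacobian} thus gives
$$
J(w/\foX)=J(w'/v')\leq J(\tilde w/\foV).
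$$
By (a), and since the closed fiber of $\foV$ is a principal prime divisor, $\omega$ is $\pi^b$ times a generator on $\foV$, for some integer $b$.
Computing the order of $\omega$ in two ways with \eqref{order}, we get $mJ(w/\foX)=b+mJ(\tilde w/\foV)$. Hence $b\leq 0$.

Let $w^\dagger$ be the restriction to $E$ of the valuation given by the closed fiber of $\foV$. It is smooth, with $w^\dagger(\omega)=b$.
By (b) it has a center on $\foX$, so $b=mJ(w^\dagger/\foX)\geq 0$. Thus $J(w^\dagger/\foX)=0$, and $w^\dagger$ is an unramified extension of $v$.
The inertia group of an extension of $w^\dagger$ to $E_1$ is then contained in $N$. It is also conjugate to $I$, which contradicts $|N|<|I|$.
\qed

%===========================================================
\section{Abelian fibrations}
\label{Fibrations}

Let $f:\foX\ra\foS$ be a projective morphism between smooth $R$-schemes that have geometrically connected fibers over $R$.
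Suppose that the generic fiber $P_0$ of $f$ is para-abelian over the function field $F_0$ of $\foS$, and set $B=\Aut^0_{P_0/F_0}$.
Then $f$ is surjective. Write $W$ for the generic fiber of $X_k\ra S_k$.

\begin{theorem}
\label{fibrations}
Suppose $p\geq 11$ and $h^0(\O_W)=1$. After enlarging $R$, the abelian variety $B$ has good reduction at the generic point of $S_k$.
The geometric generic fiber of $X_k\ra S_k$, with reduced structure, is an abelian variety.
If $k(S_k)\subset k(X_k)$ is separable, then $W$ itself is para-abelian.
\end{theorem}

\proof
Let $v$ and $v_0$ be the valuations given by $X_k$ and $S_k$. The sheaf $\omega_{\foX/R}$ is trivial on $P_0$, and $X_k$ is a principal prime divisor.
So after shrinking $\foS$ around the generic point of $S_k$, this sheaf is trivial on $\foX$.
Set $F_1=F_0(B[\ell])$ and $E_1=F_1(P_0)$. After enlarging $R$, the field $K$ is algebraically closed in $E_1$, and $v$ has a smooth extension $w_1$ to $E_1$.
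We claim that its inertia group $I$ is trivial.

Suppose not. The group $I$ is also the inertia group of $F_1^I\subset F_1$ at the restriction $v_1$ of $w_1$.
Let $\Gamma$ be the absolute Galois group of the strict henselization of $F_1^I$. Its image in $\GL(T_\ell(B))$ is an extension of $I$ by a pro-$\ell$-group $Z$.
The wild inertia subgroup is normal in $\Gamma$, and its image maps isomorphically onto the $p$-group $I$. So the image of $\Gamma$ is $I\times Z$.
The group $Z$ acts unipotently, because $B$ is semistable over $F_1$. It therefore has non-zero invariants in each $I$-isotypic component,
and $I$ acts faithfully on $V=V_\ell(B)^Z$.

Choose $N\subset I$ such that $I/N$ acts purely on $V^N$. Set $F=F_1^N$ and $P=P_0\otimes F$.
Condition (a) of Section \ref{Inertia} holds because $F_0\subset F$ is separable, and (b) holds because $f$ is proper.
By \eqref{tate} we have $V_\ell(\foG_\kappa)=V^N$, which contradicts Proposition \ref{key}. This proves the claim.

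So $\kappa(v)\subset\kappa(w_1)$ is separable. Each element of $\kappa(v_1)$ that is purely inseparable over $\kappa(v_0)$ thus lies in $\kappa(v)$,
and hence in $H^0(W,\O_W)=\kappa(v_0)$. Since the residue field extension $\kappa(v_0)\subset\kappa(v_1)$ is normal, it must be separable.
Therefore $v_1$ is unramified over $v_0$, and $B$ is semistable over the strict henselization $\Lambda$ of $\O_{v_0}$.

Apply Proposition \ref{action} to $\foY=\foX\times_\foS\Spec(\Lambda)$. It shows that $B$ has good reduction,
and that this reduction acts with finite stabilizers on the geometric generic fiber of $X_k\ra S_k$.
That fiber is irreducible of dimension $\dim(B)$, so its reduction is a single orbit, and hence an abelian variety.
In the separable case the fiber is already reduced.
\qed

%===========================================================
\section{Liftability}
\label{Liftability}

In this section $\foX$ is a smooth proper $R$-scheme with geometrically connected fibers, and $p\geq 11$.

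\begin{theorem}
\label{holonomy}
Suppose that $\omega_{X_K}$ has finite order. Let $X'\ra X_K$ be a finite \'etale Galois covering with group $G$, where $X'$ is geometrically connected.
Let $A$ be an abelian variety acting on $X'$, freely on a dense open set. Suppose that $G$ normalizes $A$, and that $G\ra\Aut(A)$ is injective.
Then the covering extends to a finite \'etale covering of $\foX$, after enlarging $R$.
\end{theorem}

\proof
The sheaf $\omega_{\foX/R}$ has finite order, because $X_k$ is a principal prime divisor. Let $E_1$ be the function field of $X'$.
We may assume that $A$ is semistable, and that the valuation given by $X_k$ has a smooth extension to $E_1$.
By purity of the branch locus, it suffices to show that the inertia group $I$ is trivial. Suppose it is not.

Let $V\subset V_\ell(A)$ be the space of Galois invariants. For $\sigma\in G$ different from the identity, $(\sigma-1)A$ is a non-zero semistable abelian variety.
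Its Tate module thus has non-zero Galois invariants, and $\sigma-1$ is injective on them. So $G$ acts faithfully on $V$.
Choose $N\subset I$ such that $I/N$ acts purely on $V^N$. Let $B\subset A$ be the image of the endomorphism $\sum_{\sigma\in N}\sigma$.
This abelian subvariety is $I$-stable and fixed pointwise by $N$, and has $V_\ell(B)=V_\ell(A)^N$.

The generic orbit of $B$ on $X'$ is a $B$-torsor $P_1$ over the field of invariants $F_1=E_1^B$. We check that $N$ acts faithfully on $F_1$.
If $\sigma\in N$ acts trivially, then $\sigma x=\beta(x)+x$ for a rational map $\beta:X'\dashrightarrow B$.
From $\sigma(a+x)=\sigma(a)+\sigma x$ we get $\sigma(a)-a=\beta(a+x)-\beta(x)\in B$ for generic $(a,x)\in A\times X'$.
So $(\sigma-1)^2=0$ on $A$, and $\sigma=1$ because it has finite order.

By Galois descent, $P=P_1/N$ is a $B$-torsor over $F=F_1^N$. It is a localization of the \'etale covering $X'/N$, so condition (a) holds.
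Condition (b) holds because $\foX$ is proper. The field $K$ is algebraically closed in $\tilde F$, since $\pi$ is a uniformizer of $\Lambda$ and $k$ is algebraically closed.
So \eqref{tate} gives $V_\ell(\foG_\kappa)=V^N$, which contradicts Proposition \ref{key}.
\qed

\begin{theorem}
\label{hyperelliptic}
Suppose that the geometric generic fiber of $\foX$ is hyperelliptic. After enlarging $R$, we have $\foX=\foA/G$ for an abelian scheme $\foA$ and a finite constant group $G$ acting freely.
In particular, $X_k$ is hyperelliptic.
\end{theorem}

\proof
By the Serre--Lang Theorem, the Galois closure of a covering by an abelian variety is again an abelian variety.
Dividing by the translations in the Galois group and enlarging $R$, we get $X_K=A/G$, where $G$ acts freely and $G\ra\Aut(A)$ is injective.
By Theorem \ref{holonomy}, the covering extends to a finite \'etale Galois covering $\foX'\ra\foX$.
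So the first cohomology of $A$ is unramified, and the N\'eron model $\foA$ is an abelian scheme \cite{ST}.
The N\'eron mapping property gives a proper birational morphism $\foX'\ra\foA$. It is an isomorphism on generic fibers and over the generic point of $A_k$.
Since $X'_k$ is irreducible, the Jacobian vanishes along no divisor. So the morphism is \'etale, and hence an isomorphism.
\qed

\medskip
As in \cite{RS}, a smooth projective variety $X$ over $k$ \emph{lifts projectively to characteristic zero} if it is the closed fiber
of a flat projective scheme $\foX$ over a discrete valuation ring of mixed characteristic. We may take this ring to be complete. Chern classes are taken in rational $\ell$-adic cohomology.

\begin{corollary}
\label{chern}
Let $X$ be a smooth projective variety in characteristic $p\geq 11$ that lifts projectively to characteristic zero.
Then $X$ is hyperelliptic if and only if $c_1=0$ and $c_2=0$.
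\end{corollary}

\proof
The condition is necessary, because pullback to a finite \'etale covering is injective on rational cohomology.
Conversely, it carries over to the geometric generic fiber by smooth and proper base change.
That fiber is then hyperelliptic, by Yau's Theorem \cite{Yau} and the Lefschetz principle. Now apply Theorem \ref{hyperelliptic}.
\qed

\begin{theorem}
\label{decomposition}
Suppose that $K$ has characteristic zero, and that $\foX$ is projective with $c_1(X_k)=0$. Let $g$ be the dimension of the abelian factor of the geometric generic fiber.
Then $X_k$ has a finite \'etale covering $(Z\times A)/H$, where $A$ is an abelian variety of dimension $g$, the subgroup scheme $H\subset A$ is infinitesimal,
and $Z$ is a connected and simply connected projective scheme with $H$-action.
\end{theorem}

\proof
After enlarging $R$, the Beauville--Bogomolov Decomposition \cite{Bea} gives a finite \'etale Galois covering $Y\times A_0\ra X_K$,
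where $Y$ is simply connected and $A_0=\Aut^0_{Y\times A_0}$ is an abelian variety of dimension $g$.
Let $G_0$ be its Galois group, $G_1\subset G_0$ be the centralizer of $A_0$, and $X'=(Y\times A_0)/G_1$. Then $b_1(X')=2g$.
The abelian variety $A_0/(A_0\cap G_1)$ acts faithfully on $X'$. Only finitely many stabilizers occur, so the action is free on a dense open set.
Theorem \ref{holonomy} applies with $G=G_0/G_1$, and gives a finite \'etale covering $\foX'\ra\foX$.

Each connected finite \'etale covering of $X'_k$ lifts to one of $\foX'$. The generic fiber of the lifting again has $b_1=2g$,
and carries a faithful action of an abelian variety isogenous to $A_0$.
The group $\pi_1(X'_k)$ has an open abelian subgroup, being a quotient of the geometric fundamental group of $X'$.
For any smooth projective variety, the abelianized fundamental group maps onto the fundamental group of the Albanese variety, with finite kernel (\cite{KaL}, Lemma 5).
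Passing to a further covering, we may thus assume that $\pi_1(X'_k)$ is abelian and torsion-free.
The Albanese map $h:X'_k\ra\Alb_{X'_k}$ is then bijective on fundamental groups, and its target has dimension $g$.

Enlarge $R$ so that $A_0$ is semistable. By Proposition \ref{action}, an abelian variety $A$ of dimension $g$ acts on $X'_k$ with finite stabilizers.
The induced homomorphism $A\ra\Alb_{X'_k}$ is an isogeny. Indeed, let $C$ be an abelian subvariety of its kernel, and $\shL$ an ample sheaf on $X'_k$.
Compose $C\ra\Pic^0_{X'_k}$, $a\mapsto a^*\shL\otimes\shL^{-1}$ with the pullback along an orbit map of $C$.
The result is a polarization of $C$. It is also zero, because the orbit is contracted by $h$. So $C=0$.

Let $H'$ be the kernel of this isogeny, and $Z=h^{-1}(0)$. The base-change of $h$ along $A\ra\Alb_{X'_k}$ is the projection $Z\times A\ra A$,
and $X'_k=(Z\times A)/H'$. An isogeny is a universal homeomorphism followed by an \'etale covering.
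So $Z\times A$ is connected and $\pi_1(Z\times A)\ra\pi_1(A)$ is bijective, whence $Z$ is simply connected. Take for $H$ the identity component of $H'$.
\qed

\medskip
In particular, $\pi_1(X_k)$ is finite if and only if the geometric generic fiber has finite fundamental group.

%===========================================================
\section{Small characteristics}
\label{Small}

Suppose that $K$ has characteristic zero, and let $\foE$ be an elliptic curve over $R$ with ordinary closed fiber. It contains a copy of $\mu_p$.
For each projective $R$-scheme $\foJ$ with $\mu_p$-action, the diagonal action on $\foE\times\foJ$ is free.
The quotient $(\foE\times\foJ)/\mu_p$ is a projective scheme, and an $\foE$-torsor over the stack $[\foJ/\mu_p]$. So it is smooth over $R$ precisely where this stack is.
The stack is smooth wherever $\foJ$ is, and possibly elsewhere.

For $p\leq 3$, take for $\foJ$ the cubic $y^2=x^3+1$, where $\mu_3$ scales $x$, or $\mu_2$ scales $y$.
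Near the cusp of the closed fiber the action is free, with quotient an open part of the affine line.
We get a smooth projective family whose generic fiber is bielliptic, and whose closed fiber is one of the quasi-bielliptic surfaces of \cite{BM}.
In characteristic five the analogous quotient is singular, but it has a simultaneous resolution:

\begin{theorem}
\label{five}
Suppose $p=5$ and $\sqrt5\in R$. There is a smooth projective $R$-scheme $\foX$ of relative dimension three whose geometric generic fiber is hyperelliptic
and whose closed fiber is uniruled. It has a morphism $f:\foX\ra\foE/\mu_5$ with para-abelian generic fiber,
such that the geometric generic fiber of its reduction is an integral rational surface.
\end{theorem}

\proof
Let $\foC$ be the projective curve of genus two over $R$ given by $y^2=x^5+1$, where $\mu_5$ scales $x$.
Its closed fiber $y^2=(x+1)^5$ is rational, and smooth except for a cusp at $(-1,0)$.
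Let $\foJ$ be the compactified Jacobian parametrizing torsion-free sheaves of rank one and degree two.
It is flat and projective over $R$ with integral fibers, and smooth at the invertible sheaves (\cite{AIK}, \cite{AK}).
The invertible sheaves on the closed fiber form a dense open set isomorphic to $\AA^2$.
Every such torsion-free sheaf other than the dualizing sheaf has $h^1=0$ and $h^0=1$.
So the Abel map $\Hilb^2_{\foC/R}\ra\foJ$ is an isomorphism away from the dualizing sheaf.

We examine $[\foJ/\mu_5]$ at the non-invertible sheaves. These correspond to subschemes $\xi\subset C_k$ of length two that contain the cusp.
The stack $[\foC/\mu_5]$ is smooth, since near the cusp it is an open part of the $y$-line.
Suppose $\xi$ consists of the cusp and a second point. There the map $\foC\times\foC\dashrightarrow\Hilb^2_{\foC/R}$ is \'etale,
and the projection to the first factor is smooth. Both are equivariant, so $[\foJ/\mu_5]$ is smooth at $\xi$.

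Now suppose that $\xi$ is supported at the cusp. It is not the canonical divisor $x=-1$, so it projects isomorphically onto the subscheme $(x+1)^2=0$ of the $x$-line.
Hence it lies in the open part of the Hilbert scheme formed by the ideals $(b,y-a)$, where, in Mumford's coordinates,
$$
b=x^2+b_1x+b_0,\qquad \deg(a)\leq 1,\qquad a^2\equiv x^5+1\pmod b,
$$
and $b_1$ is invertible. Here $\mu_5$ acts freely, since it scales $b_1$. Substitute $x=-b_1s$, and write
$$
b=b_1^2(s^2-s+t),\qquad a=\alpha s+(\beta-\alpha)/2,\qquad\lambda=-b_1^5.
$$
Then $\alpha,\beta,t,\lambda$ are coordinates on the quotient, with $\lambda$ invertible.
Modulo $s^2-s+t$ we have $s^5\equiv(t^2-3t+1)s+t(2t-1)$. So the quotient is given by
$$
\alpha\beta=\lambda(t^2-3t+1),\qquad (\beta-\alpha)^2/4-t\alpha^2-1=\lambda\, t(2t-1).
$$
Our points $\xi$ have $t=-1$ and $\beta=0$. There $t(2t-1)$ is a unit, so the second equation expresses $\lambda$ as a function of $\alpha,\beta,t$.
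Since $\beta=0$, the functions $\alpha$, $\beta'=\beta/\lambda$ and $t$ are \'etale coordinates on the ambient space, and the remaining equation is
$$
\alpha\beta'=(t-t_1)(t-t_2),\qquad t_{1,2}=(3\pm\sqrt5)/2.
$$
The blowing-up of this hypersurface along the divisor $\alpha=t-t_1=0$ is covered by two copies of $\AA^2_R$.

Let $\foX$ be the blowing-up of $\foX_0=(\foE\times\foJ)/\mu_5$ along the closure of the preimage of this divisor.
Where $\foX_0$ is smooth the center is a Cartier divisor, and nothing changes. Elsewhere $\foX$ is smooth by the above computation.
So $\foX$ is smooth and projective. Its geometric generic fiber is a free quotient of an abelian threefold by a group of order five.
Its closed fiber is birational to $(E_k\times J_k)/\mu_5$, and thus uniruled.
Finally, the projection $\foX_0\ra\foE/\mu_5$ becomes $\foE\times\foJ\ra\foE$ after a flat base-change. This gives the assertions on $f$.
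\qed

\medskip
In each of the three families the closed fiber has $c_1=c_2=0$ and contains rational curves, while the abelian factor of the generic fiber has full dimension.
So Theorems A, B and C fail for $p=2,3,5$. Taking products with abelian schemes gives counterexamples in all higher dimensions.

%===========================================================
\end{document}
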